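\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\CD}{{\mathcal D}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\Alg}{{\mathbb A}}
\newcommand{\trans}{{\mathsf T}}
\DeclareMathOperator*{\Ex}{\mathbb E}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cl}{cl}

\title{Faster Isomorphism Tests for $F$-Free and General Tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized isomorphism test for $F$-free tournaments that runs in time $2^{k^{O(1)}}\cdot n^{O(1)}$, where $k=|V(F)|$, and a deterministic one that runs in time $2^{2^{O(k)}}\cdot n^{O(1)}$. The previous bound was $2^{2^{O(k^2)}}\cdot n^{O(1)}$ [Neuen 2026]. For tournaments of VC dimension $d$ we obtain deterministic time $2^{O(d^{7/4})}\cdot n^{O(1)}$.

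We also show that isomorphism of arbitrary tournaments can be decided deterministically in time $n^{O((\log n)^{3/4})}$. This improves the bound $n^{O(\log n)}$ [Babai, Luks 1983].
\end{abstract}

\section{Introduction}

Among the special cases of the graph isomorphism problem (GI), the tournament isomorphism problem (TI) has long stood out. Automorphism groups of tournaments have odd order, so they are solvable \cite{FeitT63}, and the group-theoretic machinery for GI handles solvable groups in polynomial time. Babai and Luks \cite{BabaiL83} used this to solve TI in time $n^{O(\log n)}$. General GI has since caught up. Babai \cite{Babai16} gave a quasipolynomial algorithm, and a recent preprint of Hajiaghayi and JafariRaviz \cite{HajiaghayiJ26} reaches $n^{O(\log n)}$. The bound for TI has not moved since 1983, and it is regarded as one of the two main obstacles to faster algorithms for GI \cite{RassmannS26}.

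Progress has instead been made on restricted classes. Arvind, Ponomarenko and Ryabov \cite{ArvindPR25} treated edge-colored tournaments with a connected color of bounded degree. Grohe and Neuen \cite{GroheN26} obtained an FPT algorithm for twin-width, and Ra{\ss}mann and Schweitzer \cite{RassmannS26} obtained time $n^{O(d\log d)}$ for VC dimension $d$. Neuen \cite{Neuen26} then covered all non-trivial hereditary classes. He showed that isomorphism of $F$-free tournaments, that is, those with no subtournament isomorphic to $F$, can be decided in time $2^{2^{O(k^2)}}\cdot n^{O(1)}$ for $k=|V(F)|$. Our first result removes one level of exponentiation.

\begin{theorem}\label{thm:main}
Let $F$ be a tournament with $k$ vertices. Isomorphism of $F$-free tournaments can be decided
\begin{enumerate}[label=(\alph*),nosep]
\item by a randomized algorithm with one-sided error in time $2^{O(k^{20})}\cdot n^{O(1)}$, and
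\item deterministically in time $2^{2^{O(k)}}\cdot n^{O(1)}$.
\end{enumerate}
\end{theorem}

We have not optimized the exponent $20$. Lowering it to $1$ would put TI into randomized polynomial time. Indeed, an $n$-vertex tournament contains at most $n^k$ of the $2^{\binom k2}$ labeled tournaments on $k$ vertices, so it excludes a random $F$ with $k=2\log n+O(1)$ with high probability. This leads to the question of what can be done with no hypothesis on the input.

\begin{theorem}\label{thm:general}
Isomorphism of tournaments can be decided deterministically in time $n^{O((\log n)^{3/4})}$.
\end{theorem}

To our knowledge, this is the first improvement of the exponent of Babai and Luks. Since the VC dimension is at most $\log n$, the next theorem contains it as a special case.

\begin{theorem}\label{thm:vc}
Isomorphism of tournaments of VC dimension at most $d$ can be decided deterministically in time $2^{O(d^{7/4})}\cdot n^{O(1)}$.
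\end{theorem}

We do not obtain a polynomial-time algorithm for TI, and we do not know how to derandomize Theorem~\ref{thm:main}(a).

The algorithms for Theorems~\ref{thm:main} and~\ref{thm:vc} have the same outline as those in \cite{GroheN26,Neuen26}. They find a chain of invariant partitions in which each vertex is joined to few blocks by the next color, and they lift isomorphisms along this chain. Neuen bounds the number of blocks by embedding the vertices into an eigenspace of small dimension and applying a minimum-distance argument of Evdokimov and Ponomarenko \cite{EvdokimovP97}. The dimension can be exponential in $k$, and the packing bound costs a second exponential. Our first structural lemma keeps the minimum-distance idea but replaces dimension by Gaussian width. It derives small degree from any invariant random walk that mixes slowly although each step retains little information. For bounded VC dimension, such a walk moves to a random near twin, a notion already used in \cite{GroheN26,RassmannS26}. For $F$-free tournaments we build the walk from the almost one-directional pairs of sets given by the greedy embedding of Erd\H{o}s and Hajnal \cite{ErdosH89}. If this walk mixed quickly, we could force the edges of $F$ independently of each other.

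For Theorem~\ref{thm:general}, recall that Babai and Luks fix a vertex and recurse on its two neighborhoods, so each fixed vertex gains a factor of two. Our second structural lemma gains a factor of $2^g$ by fixing only $O(\sqrt g)$ vertices, for $g$ of order $\sqrt{\log n}$. Suppose that every set definable from so few vertices is either tiny or huge. We first show that colors are then equidistributed between huge sets. This combines the first lemma with the sifting, unbalancing and decoupling steps of Kelley and Meka \cite{KelleyM23,KelleyLM24}. Next we show that a bounded number of further vertices makes some color sparser by a constant factor. The reason is parity: all classes of the Weisfeiler-Leman coloring of a tournament have odd size. If tiny sets interfere with the count, a self-correction argument in the spirit of \cite{BlumLR93} takes its place. After $O(\sqrt g)$ rounds some color has density at most $2^{-\sqrt g}$, and from then on each fixed vertex gains about that factor. Exact counting in antisymmetric colorings has been studied before, for polynomial factoring \cite{IvanyosKS09} and in model theory \cite{AnscombeMSW24}. Our treatment of tiny sets follows the model-theoretic use of algebraic closure, as in \cite{CherlinH03}.

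\section{Preliminaries}

\subsection{Basics}

Logarithms are binary. The \emph{VC dimension} of a tournament is that of its family of out-neighborhoods. For a binary relation $d$ we write $d^{-1}$ for its inverse and $N_d(y)=\{z\mid (y,z)\in d\}$. The \emph{density} of $d$ in $Y\times Z$ is $|d\cap(Y\times Z)|/(|Y||Z|)$. Distances between probability distributions are total variation distances.

\begin{fact}[Sudakov, see \cite{LedouxT91}]\label{fact:sudakov}
There is $c_0>0$ such that, if $G$ is a standard Gaussian vector and $x_1,\dots,x_N$ have pairwise distance at least $\delta$, then $\Ex\max_i\langle G,x_i\rangle\ge c_0\delta\sqrt{\log N}$.
\end{fact}

\begin{fact}[Haussler \cite{Haussler95}]\label{fact:haussler}
A family of subsets of an $N$-element set with VC dimension at most $d$ and pairwise symmetric differences of size at least $\varepsilon N$ has at most $e(d+1)(2e/\varepsilon)^d$ members.
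\end{fact}

\subsection{Weisfeiler-Leman Algorithm}

A \emph{scheme} on a finite set $Y$ is a partition of $Y\times Y$ into \emph{colors} such that the diagonal is a color, the inverse of a color is a color, and the real span $\Alg$ of the adjacency matrices $A_c$ of the colors is closed under multiplication. The $2$-dimensional Weisfeiler-Leman algorithm ($2$-WL) refines a coloring of pairs, invariantly and in polynomial time, to one that induces a scheme on every vertex class.

The following properties are standard \cite{ChenP19}. The \emph{valency} $|N_c(y)|$ does not depend on $y$. A partition $\CQ$ of $Y$ is \emph{definable} if its equivalence relation is a union of colors. The remaining colors are its \emph{cross colors}. Its blocks have equal size, and each carries a scheme. All blocks that meet $N_c(y)$ meet it in the same number of points, and their number $\deg_\CQ(c)$ does not depend on $y$. The weak components of a union of colors are strongly connected and form a definable partition. A color is \emph{connected} if it has a single component.

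We also need higher dimensions. Let $T$ be a tournament on $V$. A \emph{system} of arity $m$ is a family $\CD$ of relations on $V$, each of arity at most $m$, that contains equality and $E(T)$. It must be closed under Boolean operations, under permuting, identifying and adding coordinates, and under the counting operations
\[R\mapsto\{\bar x\mid\text{exactly $i$ vertices $v$ satisfy $(\bar x,v)\in R$}\}.\]
Its members are called \emph{definable}, its minimal non-empty members \emph{atoms}, and its binary atoms \emph{colors}. The number of ways to extend a tuple $\bar x$ to a member of a given atom depends only on the atom of $\bar x$. In particular, for $m\ge3$ every unary atom carries a scheme. We write $\CD^*$ for the smallest system of arity $m$. The $(m-1)$-dimensional Weisfeiler-Leman algorithm computes its atoms, with invariant names, in time $n^{O(m)}$ \cite{CaiFI92}. If it does not distinguish two tournaments, then all these numbers agree in both.

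For a non-empty set $B\subseteq V^j$, let $\CD_B$ consist of the relations $R$ for which there is $\hat R\in\CD$ such that
\[R=\{\bar x\mid(\bar b,\bar x)\in\hat R\}\qquad\text{for all }\bar b\in B.\]
This is a system of arity $m-j$, and it contains all members of $\CD$ up to that arity. We abbreviate $\CD_{\{\bar b\}}$ by $\CD_{\bar b}$ and speak of definability and atoms \emph{over $\bar b$}. Note that $\CD_B\subseteq\CD_{\bar b}$ for $\bar b\in B$. Below, the arity always exceeds the lengths of the tuples in use by more than any constant we need.

\begin{fact}\label{fact:odd}
Every atom has odd size.
\end{fact}
\begin{proof}
A unary atom induces a regular tournament, so its size is odd. The size of any other atom is a product of sizes of unary atoms over tuples.
\end{proof}

Hence the blocks of a definable partition of a unary atom, or of a vertex class of $2$-WL, have odd size. Directing each pair of blocks as the majority of its edges gives the \emph{quotient tournament}.

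\begin{fact}\label{fact:naming}
Let $B$ be a class of a definable equivalence relation on tuples that has $N$ classes. If an atom $\sigma'$ of $\CD_B$ lies in the atom $\sigma$ of $\CD$, then $|\sigma'|\ge|\sigma|/N$.
\end{fact}
\begin{proof}
Let $\hat R$ define $\sigma'$. Consider the classes on which $\hat R$ defines a single relation, of size $|\sigma'|$. The union of these relations belongs to $\CD$ and contains $\sigma'$. So it contains $\sigma$.
\end{proof}

\subsection{Group Theory}

Sets of isomorphisms are represented by one member and generators of a group.

\begin{theorem}[\cite{BabaiL83,Miller83}, see {\cite[Section 2]{GroheN26}}]\label{thm:solvable}
Given two colored digraphs or two hypergraphs on $V_1$ and $V_2$, a solvable group $\Gamma\le\Sym(V_1)$ and a bijection $\theta\colon V_1\to V_2$, the isomorphisms in $\Gamma\theta$ can be computed in polynomial time.
\end{theorem}

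We collect the lifting techniques of \cite{BabaiL83,ArvindPR25,GroheN26} in one lemma, using solvable groupoids as in \cite{RassmannS26}. Fix input tournaments $T_1,T_2$. A family $(X_\alpha)$ of sets built from the vertices of either input is \emph{invariant} if every isomorphism $\varphi\colon T_i\to T_j$ acts on the indices belonging to $T_i$ and maps $X_\alpha$ to $X_{\varphi(\alpha)}$. A \emph{resolution} of the family consists of sets $H(\alpha,\beta)$ of bijections $X_\alpha\to X_\beta$ with three properties. They are closed under composition and inverses, each $H(\alpha,\alpha)$ is a solvable group, and $H(\alpha,\varphi(\alpha))$ contains the map induced by $\varphi$. By Theorem~\ref{thm:solvable}, a resolution of the two vertex sets yields $\Iso(T_1,T_2)$.

\begin{lemma}\label{lem:rules}
For invariant families, the following resolutions can be computed in polynomial time.
\begin{enumerate}[label=(R\arabic*),nosep]
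\item\label{r:small} One of $(X_\alpha)$, given the isomorphism sets between invariant tournaments on the $X_\alpha$.
\item\label{r:union} One of $(\bigcup_{j\in J_\alpha}X_{\alpha,j})_\alpha$, given resolutions of $(J_\alpha)$ and $(X_{\alpha,j})$. Also one of any invariant subsets of resolved sets.
\item\label{r:forget} One of a family $(X_\alpha)_\alpha$ of vertex sets, given one of $(X_\alpha)_{(\alpha,j)}$, where $j$ ranges over a non-empty set for each $\alpha$.
\item\label{r:comp} One of the components of invariant digraphs on vertices, given one of their out-neighborhoods, provided all weak components are strongly connected.
\item\label{r:traces} One of a family of set systems $\mathcal H_\alpha\subseteq 2^{X_\alpha}$, given one of $(X_\alpha)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rule \ref{r:small} holds because automorphism groups of tournaments are solvable.

For \ref{r:union}, color each $j\in J_\alpha$ by the class of $(\alpha,j)$ in the second groupoid, and restrict the first groupoid to color-preserving maps. Consider the bijections between the disjoint unions that permute the parts according to the first groupoid and map each part according to the second. They form a groupoid whose groups are extensions of solvable groups. Restrict it by Theorem~\ref{thm:solvable} to the maps that respect which elements coincide in the actual union, and take the induced maps. For subsets, keep the maps that preserve them.

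For \ref{r:forget}, keep only isomorphisms of the induced subtournaments and take the groupoid they generate. For \ref{r:comp}, apply \ref{r:union} repeatedly to resolve the balls of growing radius around each vertex, and then forget the center by \ref{r:forget}. Rule \ref{r:traces} is Theorem~\ref{thm:solvable} for hypergraphs.
\end{proof}

A set of invariant names is resolved by identity maps. So \ref{r:union} applies in particular to unions of atoms.

\section{First Structural Lemma}

A \emph{walk} of a scheme on $Y$ is a symmetric stochastic matrix $P\in\Alg$. Let $\lambda(P)$ be its largest eigenvalue on the orthogonal complement of the all-ones vector. Its \emph{information}
\[I(P)\coloneqq\sum_z P_{y,z}\log(|Y|P_{y,z})\]
does not depend on $y$. If all entries are at most $2^h/|Y|$, then $I(P)\le h$.

\begin{lemma}\label{lem:width}
There is an absolute constant $C_0$ with the following property. Let $\CQ$ be a definable partition of a scheme with $|\CQ|\ge2$, all of whose cross colors are connected. Let $P$ be a walk with $\lambda(P)>0$. Then some cross color $c$ satisfies
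\[\log\deg_\CQ(c)\le 1+C_0\,I(P)/\lambda(P)^2 .\]
\end{lemma}

\begin{proof}
Let $\Alg_0$ be the set of matrices in $\Alg$ whose columns sum to zero. We view the rows $M_y$ of $M\in\Alg_0$ as points. Since $MM^\trans\in\Alg$, all rows have the same length $|M|$, and $\|M_y-M_z\|$ depends only on the color of $(y,z)$. For a standard Gaussian vector $G$ put
\[w(M)\coloneqq\Ex\max_y\langle G,M_y\rangle,\qquad \rho\coloneqq\min\{w(M)\mid M\in\Alg_0,\ |M|=1\}.\]

We first bound $\rho$ from above. Let $\lambda=\lambda(P)$. The projector onto the corresponding eigenspace, within the complement of the all-ones vector, lies in $\Alg_0$. Scale it to a matrix $E$ with $|E|=1$. For $\theta>0$, Jensen's inequality gives
\[\theta\lambda\langle G,E_y\rangle=\sum_zP_{y,z}\,\theta\langle G,E_z\rangle\le I(P)+\ln\Big(\frac1{|Y|}\sum_z e^{\theta\langle G,E_z\rangle}\Big).\]
Maximizing over $y$ and taking expectations yields $\theta\lambda w(E)\le I(P)+\theta^2/2$. Hence $\rho\le\sqrt{2I(P)}/\lambda$.

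Now let $M$ attain $\rho$. Let $\delta$ be the least distance $\|M_y-M_z\|$ for $y,z$ in different blocks, and let $c$ be a color attaining it. If $\delta=0$, then all rows are equal because $c$ is connected, so $M=0$. Thus $\delta>0$. Let $D=\deg_\CQ(c)$, and assume $D\ge2$. Let $M'_y$ be the mean of the points $M_z$ for $z\in N_c(y)$. Then $M'\in\Alg_0$. These points have length $1$ and distance $\delta$ from $M_y$, so their variance is at most $\delta^2$. Therefore $|M'|^2\ge1-\delta^2$, and
\begin{equation}\label{eq:width}
w(M')^2\ge\rho^2(1-\delta^2).
\end{equation}

Take $\alpha,\beta\ge0$ with $\alpha^2+\beta^2=1$ and independent standard Gaussian vectors $G,G'$. Given $G$, let $y$ maximize $\langle G,M'_y\rangle$. The numbers $a_z=\alpha\langle G,M_z\rangle$ for $z\in N_c(y)$ have mean $\bar a=\alpha\langle G,M'_y\rangle$. Let $a^*$ be their maximum. By Markov's inequality, at least half of them are at least $2\bar a-a^*$. The corresponding vertices meet at least $D/2$ blocks, so they give at least $D/2$ points at pairwise distance at least $\delta$. With $\sigma=c_0\delta\sqrt{\log(D/2)}$, Fact~\ref{fact:sudakov} gives
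\[\Ex_{G'}\max_{z\in N_c(y)}\big(a_z+\beta\langle G',M_z\rangle\big)\ge\max\{a^*,\,2\bar a-a^*+\beta\sigma\}\ge\bar a+\beta\sigma/2 .\]
As $\alpha G+\beta G'$ is standard Gaussian, we get $\rho\ge\alpha w(M')+\beta\sigma/2$. Optimizing $\alpha$ and $\beta$ gives $\rho^2\ge w(M')^2+\sigma^2/4$. With \eqref{eq:width} this yields $\sigma^2\le4\rho^2\delta^2$, that is, $\log(D/2)\le4\rho^2/c_0^2$.
\end{proof}

\section{Second Structural Lemma}\label{sec:gap}

Let $\gamma>0$ be a small absolute constant and let $n=|V|$ be sufficiently large. We set
\[g\coloneqq\lfloor\gamma\sqrt{\log n}\rfloor,\qquad s\coloneqq2^{-g}n,\qquad t\coloneqq2^{2g},\qquad\ell\coloneqq\lceil\sqrt g\rceil+1,\qquad r\coloneqq30\ell,\]
and let $\CD^*$ have arity $2r$. We call $T$ \emph{densely primitive} if $V$ is an atom of $\CD^*$ and every non-diagonal color is connected and has valency greater than $s$.

\begin{lemma}\label{lem:gap}
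If $T$ is densely primitive, then there is a set $U\subseteq V$ with $t<|U|\le s$ that is definable in $\CD^*$ over a tuple of length at most $r$.
\end{lemma}

We first prove that colors are equidistributed. Then we assume that the lemma fails and construct sparser and sparser colors.

\subsection{Equidistribution of Colors}

Let $Y,Z$ be unary atoms of a system. A color $d\subseteq Y\times Z$ is \emph{generic} if $|N_d(y)|>s$ for $y\in Y$. Its density in $Y\times Z$ then exceeds $2^{-g}$. We call $Y$ \emph{irreducible} if $|Y|>s$ and $Y$ has a definable partition into blocks of size at most $t$ whose cross colors are all generic and connected. If $T$ is densely primitive, then $V$ is irreducible in $\CD^*$.

\begin{lemma}\label{lem:mixing}
Let $Y,Z$ be irreducible in $\CD$, and let $d\subseteq Y\times Z$ be a generic color of density $\delta$. Let $Y'\subseteq Y$ and $Z'\subseteq Z$ be definable over some tuple and have size at least $2^{-4g}n$. Then the density of $d$ in $Y'\times Z'$ lies between $0.9\delta$ and $1.1\delta$.
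\end{lemma}

\begin{proof}
Let $\Omega$ be the atom of the tuple. The definitions of $Y'$ and $Z'$ give sets $Y_x\subseteq Y$ and $Z_x\subseteq Z$ for every $x\in\Omega$. The numbers $|Y_x|$, $|Z_x|$ and $|d\cap(Y_x\times Z_x)|$ do not depend on $x$. Let $f_y(x)=|Y|/|Y'|$ if $y\in Y_x$, and $f_y(x)=0$ otherwise. Inner products refer to the uniform distribution on $\Omega$. We have $\Ex_yf_y(x)=1$ and, since $Y$ is an atom, $\Ex_xf_y(x)=1$. The kernel $K(y,y')=\langle f_y,f_{y'}\rangle$ is constant on colors and takes values in $[0,2^{4g}]$. Moreover, $K-1$ is the Gram matrix of the functions $f_y-1$.

Call a pair in $Y\times Y$ a \emph{cross pair} if its entries lie in different blocks. The other pairs have density at most $t/s$. We choose $\gamma$ so small that the error terms of the form $2^{O(g^2)}t/s$ below are at most $n^{-1/2}$. Put $\varepsilon=1/600$ and $\theta=10\varepsilon$.

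\begin{claim}
The maximum $\kappa$ of $K$ on cross pairs is at most $1+\theta$.
\end{claim}
\begin{proof}
Let $p=g/\varepsilon$ and $m_j=\Ex K(y,y')^j$. Then $m_p\ge1$, and
\[\alpha\coloneqq m_{p+1}/m_p\ge m_p^{1/p}\ge2^{-g/p}\kappa\ge(1-\varepsilon)\kappa.\]
Sample $y,y'\in Y$ and $O=(x_1,\dots,x_p)\in\Omega^p$ with probability proportional to $\prod_if_y(x_i)f_{y'}(x_i)$. Then $y$ is uniform, and $y,y'$ are independent and identically distributed given $O$. The transition matrix from $y$ to $y'$ is $P_{y,y'}=K(y,y')^p/(|Y|m_p)$. This is a positive semidefinite walk with $I(P)\le4gp$. Every cross color meets at least $s/t\ge\sqrt n$ blocks. So Lemma~\ref{lem:width} gives $\lambda(P)\le1/2$ if $\gamma$ is small enough.

Let $O'$ be a second copy of $O$, independent of $O$ given $y$. Consider the conditional expectations
\[v_O=\Ex[f_y\mid O],\qquad v_{O'}=\Ex[f_y\mid O'],\qquad v=\Ex[f_y\mid O,O'].\]
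We have $\Ex\|v_O\|^2=\alpha$. Likewise, $\Ex\|v\|^2$ is the mean of $K$ on two independent samples from the law of $y$ given $(O,O')$. Since $\Pr(O,O'\mid y)\le2^{16gp}|\Omega|^{-2p}$, these samples share a block with probability at most
\[\sum_{O,O'}t\cdot\max_y\Pr(y,O,O')\le2^{16gp}\,t/s.\]
Hence $\Ex\|v\|^2\le\kappa+\varepsilon$. So $\Ex\|v-v_O\|^2=\Ex\|v\|^2-\alpha\le\varepsilon(\kappa+1)$, and therefore
\[\Ex\|v_O-v_{O'}\|^2\le4\varepsilon(\kappa+1).\]
On the other hand, $P^2\preceq P/2$ on the complement of the all-ones vector. This gives
\[\Ex\langle v_O,v_{O'}\rangle=\Ex_y\Big\|\sum_{y'}P_{y,y'}f_{y'}\Big\|^2\le1+\frac{\alpha-1}2,\]
so $\Ex\|v_O-v_{O'}\|^2\ge\alpha-1$. Altogether $(1-\varepsilon)\kappa-1\le4\varepsilon(\kappa+1)$, which implies $\kappa\le1+10\varepsilon$.
\end{proof}

All moments $\Ex(K-1)^j=\|\Ex_y(f_y-1)^{\otimes j}\|^2$ are non-negative. If $K\le1-2\theta$ on some cross color, then for odd $j\in\{g+2,g+3\}$ the moment would be at most $\theta^j-2^{-g}(2\theta)^j+n^{-1/2}<0$. Hence $|K-1|\le2\theta$ on all cross pairs. For even $j\in\{g,g+1\}$ we conclude that $\Ex(K-1)^j\le(3\theta)^j$.

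Define $f'_z$ from the sets $Z_x$ in the same way, and let $L(y,z)=\langle f_y-1,f'_z-1\rangle$. For the same even $j$, the Cauchy-Schwarz inequality gives
\[\Ex L^j=\big\langle\Ex_y(f_y-1)^{\otimes j},\,\Ex_z(f'_z-1)^{\otimes j}\big\rangle\le(3\theta)^j.\]
The function $L$ has a constant value $L_d$ on $d$, and $\delta\ge2^{-g}$. So $|L_d|\le6\theta=0.1$. Summing $\langle f_y,f'_z\rangle$ over $(y,z)\in d$ shows that the density of $d$ in $Y'\times Z'$ equals $(1+L_d)\delta$.
\end{proof}

\begin{corollary}\label{cor:mixing}
\begin{enumerate}[label=(\alph*),nosep]
\item Let $Y,Z$ be irreducible, let $U$ be a unary atom, and let $d\subseteq Y\times Z$, $e\subseteq Y\times U$ and $e'\subseteq Z\times U$ be generic colors. Then $|N_e(y)\cap N_{e'}(z)|>t$ for all $(y,z)\in d$.
\item Let $T$ be densely primitive. If $Y',Z'$ are definable over a tuple and have size at least $2^{-4g}n$, then $E(T)$ has density between $0.4$ and $0.6$ in $Y'\times Z'$.
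\end{enumerate}
\end{corollary}
\begin{proof}
For (a), apply the lemma to the two neighborhoods of each $u\in U$. Double counting bounds the intersection from below by $0.9\cdot2^{-2g}|U|$. For (b), sum over the colors in $E(T)$.
\end{proof}

\subsection{Tiny and Huge Sets}

For the rest of this section, $T$ is densely primitive and we assume that Lemma~\ref{lem:gap} fails. A set is \emph{tiny} if its size is at most $t$, and \emph{huge} if its size exceeds $s$. All our systems arise from $\CD^*$ by repeatedly passing from $\CD$ to some $\CD_B$. The \emph{depth} of a system is the sum of the tuple lengths used. Depth plus the number of further parameters will never exceed $r$. So every definable set of vertices that we meet is tiny or huge.

Given a system, let $\cl(\bar x)$ be the union of the tiny unary atoms over $\bar x$. Adding these atoms one at a time and using $2t\le s$ shows that $\cl(\bar x)$ is tiny. If $u\in\cl(\bar x)$ and $v\in\cl(\bar xu)$, then $v\in\cl(\bar x)$, because $t^2\le s$. If $v\in\cl(\bar xu)\setminus\cl(\bar x)$, then double counting shows that the atom of $u$ over $\bar xv$ has size at most $nt/s\le s$, so $u\in\cl(\bar xv)$. Thus $\cl$ is a matroid closure on tuples of the permitted lengths, and we use the corresponding notion of \emph{independence}. The atom of an independent $j$-tuple has more than $s^j$ elements, and that of a dependent one has at most $tn^{j-1}$. A color between huge atoms is generic exactly if its pairs are independent.

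\begin{lemma}\label{lem:boxes}
Let $j\le3$ and $H=V\setminus\cl(\emptyset)$. There is a definable partition of $H^j$ into at most $2^{jg}$ \emph{boxes} $B=X_1\times\dots\times X_j$ such that each $X_i$ is irreducible in $\CD_B$. Tuples of length at most $3$ are independent in $\CD_B$ exactly if they are independent in $\CD$.
\end{lemma}
\begin{proof}
The products of huge atoms form a definable partition of $H^j$ into products of huge sets. Among all such partitions choose one with the most parts. It has at most $2^{jg}$ parts. Let $B$ be one of them. Its sides are definable in $\CD_B$.

No side $X_i$ has a proper partition into huge sets that is definable in $\CD_B$. Otherwise, apply the defining relation to every part for which it is independent of the representative and gives such a partition of the $i$-th side. This yields a finer partition definable in $\CD$.

By Fact~\ref{fact:naming}, the atoms of $\CD_B$ in $X_i$ have size at least $2^{-3g}s>t$, so they are huge. Hence $X_i$ is an atom. The components of a generic color on $X_i$ are huge, so every such color is connected. The other colors form the equivalence relation $v\in\cl(u)$, whose classes are tiny. So $X_i$ is irreducible. The last assertion follows from Fact~\ref{fact:naming}, since $2^{-3g}s^i>tn^{i-1}$ for $i\le3$.
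\end{proof}

\begin{lemma}\label{lem:sparse}
Let $Y,Z$ be irreducible in a system of depth at most $28\ell$. Then every generic color $d\subseteq Y\times Z$ has density $\delta>2^{-\ell}$.
\end{lemma}
\begin{proof}
Suppose $\delta\le2^{-\ell}$, and let $Y_0=Y$. Let $Y_i\subseteq Y$ be huge and definable over $z_1,\dots,z_i$. The vertices $z\in Z$ with $|N_{d^{-1}}(z)\cap Y_i|<\delta|Y_i|/2$ form a set definable over the same tuple. It is not huge by Lemma~\ref{lem:mixing}, so it is tiny. The same holds for the vertices with $|N_{d^{-1}}(z)\cap Y_i|>2\delta|Y_i|$. Choose $z_{i+1}\in Z$ outside both sets and let $Y_{i+1}=N_{d^{-1}}(z_{i+1})\cap Y_i$. This set has more than $2^{-g-1}s>t$ elements, so it is huge again. But $|Y_{\ell-1}|\le2^{-(\ell-1)^2}n\le s$, a contradiction.
\end{proof}

\subsection{Splitting a Color by Parity}

\begin{lemma}\label{lem:parity}
In $\CD^*$, the closure of some tuple of length at most $7\ell$ contains a vertex that is not an entry of the tuple.
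\end{lemma}
\begin{proof}
Suppose not. Then in a system of depth at most $6\ell$, every non-diagonal color $d\subseteq Y\times Z$ between huge atoms is generic. Indeed, such a system is contained in $\CD^*_{\bar b}$ for a tuple $\bar b$ of length at most $6\ell$. If $d$ were not generic, each $N_d(y)$ would consist of entries of $\bar b$, and so would their union $Z$.

For $i=0,\dots,2\ell$ we construct a system $\CD$ of depth $3i$, irreducible sets $Y,Z$, and a generic color $d\subseteq Y\times Z$ of density $\delta\le0.55^i$. This contradicts Lemma~\ref{lem:sparse}. We start with $\CD^*$ and $Y=Z=V$.

For the step, note that $Y\times Z$ contains edges in both directions by Corollary~\ref{cor:mixing}(b). So it contains a non-diagonal color $c\ne d$. Fix $(y,z)\in d$. The set $\{a\in Y\mid(a,z)\in c\}$ is an atom over $z$, so it has odd size. It does not contain $y$. Partition it by the color of $(a,y)$. The number of non-diagonal colors in $Y\times Y$ is even, since inversion pairs them up. So some such color $c'$ occurs an even number $p$ of times, possibly zero.

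Fix $a\in Y$ and let $R=N_{c'}(a)\times N_c(a)$. Double counting gives $|Y|\cdot|d\cap R|=|d|\cdot p$. Since $|Y|$ is odd, $|d\cap R|$ is even. The set $R$ has odd size and is a union of boxes of $\CD_a$, each of odd size. So it consists of an odd number of boxes, and one of them, $B$, has $|d\cap B|$ even. By Lemma~\ref{lem:mixing} we have $0<|d\cap B|\le1.1\delta|B|$. The colors of $(\CD_a)_B$ have odd size, so $d\cap B$ consists of at least two of them. They are non-diagonal, hence generic. The smallest has density at most $0.55\delta$ in $B$.
\end{proof}

\subsection{Splitting a Color by Translations}

We now turn the dependency given by Lemma~\ref{lem:parity} into a family of definable bijections.

\begin{lemma}\label{lem:lines}
There are a system $\CD_0$ of depth at most $11\ell$, irreducible sets $X,X'$ and an atom $\tau\subseteq V\times X\times X'$ with the following properties. In every $(a,y,w)\in\tau$, any two entries are independent and $a\in\cl(y,w)$. Moreover, given $a$, each of $y$ and $w$ determines the other.
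\end{lemma}
\begin{proof}
Take a shortest tuple as in Lemma~\ref{lem:parity}. Since $T$ is densely primitive, it has length at least two. Write it as $\bar bay$, and let $w$ be the additional vertex in its closure. Let $\CD=\CD^*_{\bar b}$. By minimality, $\cl(u)$ in $\CD$ consists of $u$ and the entries of $\bar b$, for every vertex $u$. So $a,y,w$ are pairwise independent, and each lies in the closure of the other two.

Let $B=U\times X\times X'$ be the box containing $(a,y,w)$, and let $\tau$ be the atom of this triple in $\CD_B$. Let $q$ be the number of $w'$ with $(a,y,w')\in\tau$, and $q'$ the number of $y'$ with $(a,y',w)\in\tau$. We claim that $qq'<2^{3\ell+2}$. In the proof of this claim, closures refer to $\CD$.

Let $S\subseteq X\cap\cl(\bar x)$. For $a'\in U\setminus\cl(\bar x)$ put
\[S(a')=\{w'\mid(a',y',w')\in\tau\text{ for some }y'\in S\}\subseteq X'\cap\cl(\bar xa').\]
Distinct $y',y''\in S$ contribute disjoint sets. Otherwise $y''\in\cl(a',y')\setminus\cl(y')$, and so $a'\in\cl(y',y'')\subseteq\cl(\bar x)$. By Lemma~\ref{lem:sparse}, each $y'\in S$ occurs in $\tau$ together with at least $2^{-\ell}|U|$ vertices $a'$. At least half of these lie outside $\cl(\bar x)$. So some $a'$ has $|S(a')|\ge2^{-\ell-1}q|S|$. The same step from $X'$ to $X$ gives the factor $2^{-\ell-1}q'$. If $qq'\ge2^{3\ell+2}$, then $4\ell$ steps starting from $S=\{y\}$ produce a closure of size at least $2^{2\ell^2}>t$. This proves the claim.

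Now work in $\CD_B$. Suppose $q>1$, and take distinct $w_1,w_2$ with $(a,y,w_i)\in\tau$. By Corollary~\ref{cor:mixing}(a) in $\CD^*$, more than $t$ vertices $u$ satisfy $(w_1,u),(u,w_2)\in E(T)$. Choose one outside $\cl(a,y)$ and pass to the system over $u$. The $q$ possible third entries now fall into at least two atoms over $(a,y)$. Replace $w$ by a member of the smallest. The triple remains dependent and pairwise independent, $q$ is at least halved, and $q'$ does not grow. We treat $q'>1$ symmetrically. After at most $3\ell+2$ steps we have $q=q'=1$. Finally, pass to the system of the box containing $(y,w)$, and let $X,X'$ be its sides.
\end{proof}

For $\bar a=(a_1,a_2)$, define a partial bijection $\psi_{\bar a}$ of $X$ by setting $\psi_{\bar a}(y)=y'$ if $(a_1,y,w)$ and $(a_2,y',w)$ lie in $\tau$ for some $w$. Let $\CD$ be a system derived from $\CD_0$, and let $y,y'\in X$ be independent in $\CD$. By Corollary~\ref{cor:mixing}(a) in $\CD_0$, more than $t$ vertices $w$ extend both $y$ and $y'$ to triples of $\tau$. So we can choose $w$ outside the closure of any given tuple. We obtain $\bar a$ with
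\begin{equation}\label{eq:translation}
\psi_{\bar a}(y)=y'\qquad\text{and}\qquad\cl(\bar a,y)=\cl(y,y',w).
\end{equation}
If $w\notin\cl(y,y')$, then $(\bar a,y)$ is independent.

\begin{lemma}\label{lem:selfcorrect}
Let $\CD$ be derived from $\CD_0$ and have depth at most $25\ell$. Let $Y\subseteq X$ be irreducible in $\CD$, and let $d\subseteq Y\times Y$ be a generic color of density $\delta$. Then there are a system derived from $\CD$ whose depth is larger by $7$, an irreducible set $Y''\subseteq X$, and a generic color of density at most $0.61\delta$ in $Y''\times Y''$.
\end{lemma}
\begin{proof}
By Corollary~\ref{cor:mixing}(a) there are independent $y,y',y''\in Y$ with $(y,y'),(y,y''),(y',y'')\in d$. Choose $w\notin\cl(y,y',y'')$ and $\bar a$ as in \eqref{eq:translation}. Choose $w'\notin\cl(y,y',y'',w)$ and $\bar b$ such that $(y,y'',w',\bar b)$ lies in the atom of $(y,y',w,\bar a)$. Then $\psi_{\bar b}(y)=y''$. The five independent vertices $y,y',y'',w,w'$ lie in $\cl(\bar a,\bar b,y)$. So $(\bar a,\bar b,y)$ is independent as well. Moreover, $(y',y'')$ is independent over $\bar a$ and also over $\bar b$.

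Call the boxes of pairs given by Lemma~\ref{lem:boxes} for $\CD_{\bar a}$ the \emph{$\bar a$-boxes}. The same defining relation, applied to $\bar b$, gives the \emph{$\bar b$-boxes}.

\begin{claim}
Some $\bar a$-box contains two pairs of $d$ that are both independent over $\bar a$ and lie in different atoms over $\bar a$.
\end{claim}
\begin{proof}
Suppose not. This is a definable property of $\bar a$, so it also holds for $\bar b$. For $u$ in the atom of $y$ over $\bar a\bar b$, write $u'=\psi_{\bar a}(u)$ and $u''=\psi_{\bar b}(u)$. Both lie in $Y$. Let $W$ be the set of those $u$ in this atom for which
\begin{itemize}[nosep]
\item $(u',u'')$ and $(u,u')$ lie in the same $\bar a$-boxes as $(y',y'')$ and $(y,y')$, respectively, and
\item $(u',u'')$ and $(u,u'')$ lie in the same $\bar b$-boxes as $(y',y'')$ and $(y,y'')$, respectively.
\end{itemize}
This is a block of a definable partition of a huge atom into at most $2^{8g}$ blocks, so it is huge. By Lemma~\ref{lem:mixing}, more than $tn$ pairs of $d$ lie in $\psi_{\bar a}(W)\times\psi_{\bar b}(W)$. So there are $u_1,u_2\in W$, independent over $\bar a\bar b$, with $(u_1',u_2'')\in d$.

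Boxes are products. Hence $(u_1',u_2'')$ shares its $\bar a$-box and its $\bar b$-box with $(y',y'')$. By assumption, the two pairs lie in the same atom over $\bar a$, and in the same atom over $\bar b$. Applying $\psi_{\bar a}^{-1}$ to the first entries and using $(y,y'')\in d$ gives $(u_1,u_2'')\in d$. Applying $\psi_{\bar b}^{-1}$ to the second entries and using $(y,y')\in d$ gives $(u_2,u_1')\in d$.

Now $(u_2,u_1')$ lies in the $\bar a$-box of $(y,y')$, and $(u_1,u_2'')$ lies in the $\bar b$-box of $(y,y'')$. Let $\sigma$ be the atom of $(\bar a,u_2,u_1')$. By assumption, every pair of $d$ in the $\bar a$-box of $(y,y')$ that is independent over $\bar a$ extends $\bar a$ to a member of $\sigma$. This is a definable property of $(\bar a,y,y')$, so $(\bar b,y,y'')$ has it too. Thus $(\bar b,u_1,u_2'')\in\sigma$. Applying $\psi_{\bar a}^{-1}$ and $\psi_{\bar b}^{-1}$ to the last entries shows that $(u_2,u_1)$ and $(u_1,u_2)$ have the same color. This is impossible in a tournament.
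\end{proof}

Let $B=Y'\times Z'$ be the box from the claim, and let $\CD'=(\CD_{\bar a})_B$. By Lemma~\ref{lem:boxes}, $d\cap B$ contains two generic colors of $\CD'$. By Lemma~\ref{lem:mixing}, one of them, $d_1$, has density at most $0.55\delta$ in $B$.

It remains to move $d_1$ into a single irreducible set. Take $(y_1,z_1)\in d_1$. By \eqref{eq:translation} in $\CD'$, there is a pair $\bar c$ with $\psi_{\bar c}(y_1)=z_1$ and $y_1\notin\cl(\bar c)$. Let $Y''$ be the box of $y_1$ in $\CD'_{\bar c}$, for $j=1$, and pass to its system. Then $Y''\subseteq Y'$ and $\psi_{\bar c}(Y'')\subseteq Z'$. By Lemma~\ref{lem:mixing} in $\CD'$, the definable relation
\[\{(u,v)\in Y''\times Y''\mid(u,\psi_{\bar c}(v))\in d_1\}\]
has density at most $1.1\cdot0.55\delta\le0.61\delta$ and more than $tn$ elements. So it contains a generic color.
\end{proof}

\subsection{Proof of the Second Structural Lemma}

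\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Assume that the lemma fails. Start with $\CD_0$, the set $X$ and any generic color on $X$, and apply Lemma~\ref{lem:selfcorrect} $2\ell$ times. We reach a system of depth at most $25\ell$ with an irreducible set that carries a generic color of density at most $0.61^{2\ell}<2^{-\ell}$. This contradicts Lemma~\ref{lem:sparse}.
\end{proof}

\section{Isomorphism Test for General Tournaments}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We compute $\Iso(T_1,T_2)$ recursively, using brute force for bounded $n$. Compute $\CD^*$ for both inputs, with the parameters of Section~\ref{sec:gap}, and reject if they are distinguished. Every choice below is a choice of atoms and is made identically in both inputs. We resolve the vertex sets as follows.

\emph{Case 1: $V$ is not an atom.} Make one recursive call for each pair of corresponding unary atoms. Reject if one of them finds no isomorphism. Otherwise these calls resolve the atoms, and \ref{r:union} applies.

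\emph{Case 2: $V$ is an atom and some non-diagonal color is disconnected.} Its components have odd size $b$ with $3\le b\le n/3$. Resolve the components with at most $(2n/b)^2$ calls and the quotient tournaments with at most four calls. Then apply \ref{r:union}.

\emph{Case 3: $V$ is an atom and some connected color has valency at most $s$.} Resolve its neighborhoods recursively and apply \ref{r:comp}.

\emph{Case 4: the inputs are densely primitive.} For a tuple $\bar x$, let $K(\bar x)$ be the union of the unary atoms over $\bar x$ that have size at most $s$. By \ref{r:small} and \ref{r:union}, the sets $K(\bar x)$ for $|\bar x|\le r$ can be resolved with $n^{O(r)}$ calls of size at most $s$. We have $K(\emptyset)=\emptyset$ and $t\ge r2^g$. So by Lemma~\ref{lem:gap} there is a shortest tuple $\bar bu$, of length at most $r$, with $|K(\bar bu)|>(|\bar b|+1)2^g$. Then $|K(\bar b)|\le t$, and $N=K(\bar bu)\setminus K(\bar b)$ has more than $2^g$ elements.

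We first resolve a set $U$ with $|U|\ge2^{-3g}n$ that is definable over $\bar bu$, simultaneously for all tuples in the atom of $\bar bu$. If $N$ contains an atom over $\bar bu$ of at least this size, let $U$ be that atom.

Otherwise let $U$ be the atom of $u$ over $\bar b$. For $v\in N$, the atom of $v$ over $\bar b$ has more than $s$ elements, while its atom over $\bar bu$ has fewer than $2^{-3g}n$. By double counting, the atom of $u$ over $\bar bv$ has fewer than $2^{-2g}|U|$ elements. Hence $u\in K(\bar bv)$. Also $|U|>t$, so $U\not\subseteq K(\bar b)$ and $|U|>s$. Form the undirected graph on $V$ in which $v$ and $v'$ are adjacent if $v\in K(\bar bv')$ and $v'\in K(\bar bv)$. Its components are resolved by \ref{r:comp}. Every vertex of $U$ has more than $2^g$ neighbors, so fewer than $s$ components meet $U$. They induce a definable partition of $U$. We resolve its quotient tournament recursively, and then $U$ by \ref{r:union}.

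Now partition $V$ into \emph{cells} according to the set of out-neighbors in $U$. A cell is definable over $\bar bu$ and any one of its vertices. The out-neighbors of the cell in $U$, or the remaining vertices of $U$, form a set of size at least $2^{-4g}n$. The density of edges from the cell to this set is $1$ or $0$. By Corollary~\ref{cor:mixing}(b), every cell therefore has size at most $s$. We resolve the cells recursively and the set of out-neighborhoods in $U$ by \ref{r:traces}. Then \ref{r:union} resolves $V$ relative to $\bar bu$, and \ref{r:forget} removes the tuple.

\emph{Running time.} Outside recursive calls we spend time $n^{O(r)}=2^{O((\log n)^{5/4})}$. Let $f(n)=2^{C(\log n)^{7/4}}$ for a large constant $C$. For $n'\le n$ we have
\[f(n')\le f(n)\cdot(n'/n)^{C(\log n)^{3/4}}.\]
By induction, the calls in Case 1 cost at most $f(n)\sum_i(n_i/n)^2\le(1-1/n)f(n)$, where the $n_i$ are the sizes of the atoms. The calls in Case 2 cost at most $f(n)/2$. In Cases 3 and 4 they cost at most
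\[n^{O(r)}f(s)\le n^{O(r)}\,2^{-Cg(\log n)^{3/4}}f(n)\le f(n)/2,\]
because $g(\log n)^{3/4}=\Theta((\log n)^{5/4})$. So the total time is at most $f(n)$.
\end{proof}

\section{Isomorphism Tests for Hereditary Classes}

We run $2$-WL on both inputs, possibly with additional invariant colors, and reject if it distinguishes them. A \emph{piece} is a component of a non-diagonal color inside a vertex class. It carries a scheme and induces a regular tournament whose adjacency matrix lies in the algebra of that scheme.

\begin{lemma}\label{lem:lift}
Let $L\ge1$. Suppose that every piece has at most $2^L$ vertices or has a walk $P$ with $\lambda(P)>0$ and $I(P)/\lambda(P)^2\le L$. Then $\Iso(T_1,T_2)$ can be computed in time $2^{O(L^{7/4})}\cdot n^{O(1)}$.
\end{lemma}
\begin{proof}
By \ref{r:union} it suffices to resolve each vertex class $X$. Starting with the partition into singletons, we build a chain of definable partitions of $X$ and resolve their blocks.

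Let $\CQ$ be the current partition, with $|\CQ|\ge2$. Among the components of its cross colors, let $Z$ be a smallest one. Every cross color that occurs in $Z\times Z$ has its neighborhoods within $Z$, and it is connected on $Z$ by minimality. Apply Lemma~\ref{lem:width}, or the bound on $|Z|$, to the partition that $\CQ$ induces on $Z$. We see that some cross color $c$ has $\deg_\CQ(c)\le2^{O(L)}$. The algorithm picks a cross color $c$ of least degree.

For each vertex $v$, the blocks meeting $N_c(v)$ induce a subtournament of the quotient tournament with $2^{O(L)}$ vertices. We resolve these sets of blocks by \ref{r:small} and the algorithm of Theorem~\ref{thm:general}, in time $2^{O(L^{7/4})}$ for each pair. By \ref{r:union}, the union of the blocks meeting $N_c(v)\cup\{v\}$ is resolved. These unions are the out-neighborhoods of a digraph that is a union of colors. Its components form a strictly coarser definable partition, and \ref{r:comp} resolves them. The chain has at most $\log n$ steps.
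\end{proof}

\subsection{Deterministic Algorithms}

Let $Z$ be a piece with $N\ge3$ vertices, adjacency matrix $A$ and out-degree $\Delta=(N-1)/2$. Let $\bar A$ arise from $A$ by subtracting $\Delta/N$ from every entry. Its rows and columns sum to zero.

\begin{proof}[Proof of Theorem~\ref{thm:vc}]
Call $y,z\in Z$ \emph{close} if their out-neighborhoods in $Z$ differ in at most $N/20$ vertices. This relation is a union of colors. Apply Fact~\ref{fact:haussler} to a maximal set of pairwise non-close vertices. It shows that every vertex is close to at least $2^{-O(d)}N$ vertices. So the walk $P$ that moves to a uniformly random close vertex has $I(P)=O(d)$. Each row of $\bar A$ has squared length $(N^2-1)/(4N)\ge2N/9$. The rows of close vertices have squared distance at most $N/20$. Testing $P$ on the columns of $\bar A$ gives $\lambda(P)\ge1-9/80$. So Lemma~\ref{lem:lift} applies with $L=O(d)$.
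\end{proof}

For $F$-free tournaments we use the greedy embedding of \cite{ErdosH89} in the following form.

\begin{lemma}\label{lem:pairs}
Let $0<\varepsilon\le1/8$, and let $T$ be an $F$-free tournament with $N\ge\varepsilon^{-k-1}$ vertices. There is an isomorphism-invariant distribution $\nu$, samplable in polynomial time, on pairs $R=(R^+,R^-)$ of vertex sets with the following properties. Both sets have size at least $\varepsilon^kN/(2k)$, and $E(T)$ has density at least $1-2\varepsilon$ in $R^+\times R^-$.
\end{lemma}
\begin{proof}
Let $V(F)=\{1,\dots,k\}$. We embed the vertices of $F$ in order. Before step $i$, each $j\ge i$ has a candidate set $Y_j$ of size at least $\varepsilon^{i-1}N$. Initially $Y_j=V(T)$. For $j>i$, call $v\in Y_i$ \emph{$j$-bad} if fewer than $\varepsilon|Y_j|$ vertices of $Y_j$ are joined to $v$ in the direction that $F$ prescribes between $j$ and $i$. If for some $j$ at least $|Y_i|/(2k)$ vertices are $j$-bad, take the least such $j$. Output the set of $j$-bad vertices and $Y_j$, in the appropriate order. Otherwise, map $i$ to a uniformly random vertex of $Y_i$ that is not bad for any $j$, and shrink the candidate sets accordingly. Since $T$ is $F$-free, the process ends with an output.
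\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $Z$ be a piece with $N\ge8^{k+1}$ vertices. Lemma~\ref{lem:pairs} with $\varepsilon=1/8$ shows that the operator norm satisfies $\|\bar A\|\ge\frac14\sqrt{|R^+||R^-|}\ge2^{-O(k)}N$. The walk $P=AA^\trans/\Delta^2$ has entries at most $3/N$, and $\lambda(P)=\|\bar A\|^2/\Delta^2\ge2^{-O(k)}$. So Lemma~\ref{lem:lift} applies with $L=2^{O(k)}$.
\end{proof}

\subsection{The Randomized Algorithm}

Let $C$ be a large constant, and set
\[\varepsilon=\frac1{10k^3},\qquad h=\lceil\log(2k\varepsilon^{-k})\rceil,\qquad M=\lceil Ckh^3\varepsilon^{-2}\rceil.\]
Let $T$ be $F$-free with $N\ge2^{Ch}$ vertices, and take $\nu$ from Lemma~\ref{lem:pairs}. For a sign $\sigma\in\{+,-\}$, draw $R$ from $\nu$ and then $y$ uniformly from $R^\sigma$. Let $\pi^\sigma$ be the law of $y$. A \emph{$\sigma$-label} of $y$ is a sample from the conditional law of $R$ given $y$. We call $T$ \emph{balanced} if $|N\pi^\sigma(y)-1|\le1/N$ for all $y$ and $\sigma$.

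For balanced $T$ we define a distribution $Q$ on pairs $(y,y')$. Choose $y$ uniformly, and draw $M$ independent labels of $y$ of each sign. Let $S$ be the intersection of the $2M$ corresponding sets $R^\sigma$, and choose $y'$ uniformly from $S$. The distribution $Q$ is invariant. Labels can be drawn by rejection, so $Q$ can be sampled in expected time $2^{O(h)}N^{O(1)}$.

\begin{lemma}\label{lem:slow}
Let $T$ be balanced, and suppose that the probabilities $Q(y,y')$ vary by at most $N^{-3}$ on each color of a scheme on $V(T)$. Then the scheme has a walk $P$ with $I(P)\le2M(h+1)$ and $\lambda(P)\ge1/2$.
\end{lemma}
\begin{proof}
Let $\bar Q$ arise from $Q$ by symmetrizing and then averaging over each color. It has distance at most $1/N$ from the symmetrization of $Q$, and $P=N\bar Q$ is a walk. A sequence of labels $R_1,\dots,R_{2M}$ with intersection $S$ has probability at most $\frac{|S|}N\prod_i2^{h+1}\nu(R_i)$. By convexity of relative entropy,
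\[I(P)\le\Ex\log\frac N{|S|}\le\log\Ex\frac N{|S|}\le2M(h+1).\]
Suppose that $\lambda(P)<1/2$. We construct a copy of $F$.

\begin{claim}
Let $y$ be uniform, and let $R_1,\dots,R_j$ with $j<k$ be independent labels of $y$ with prescribed signs. Then the law of $(R_1,\dots,R_j)$ has distance at most $7j\varepsilon$ from $\nu^{\otimes j}$.
\end{claim}
\begin{proof}
Let $\phi(R_1,\dots,R_j)$ take values in $[0,1]$. Fix $R$ and let
\[u(y)=\Ex[\phi(R_1,\dots,R_{j-1},R)\mid y].\]
We show that $u$ is concentrated. Put $\beta=\varepsilon2^{-h}/8$, $J=\lceil6\log(1/\beta)\rceil=O(h)$ and $\zeta=\varepsilon/(2J)$.

The labels in the definition of $Q$ contain $\lfloor M/k\rfloor$ disjoint groups with the required signs. By Hoeffding's inequality, the average of $\phi$ over these groups is within $\zeta$ of $u(y)$, except with probability $\beta/6$. Given the labels, $y$ is distributed on $S$ proportionally to $(\pi^+(y)\pi^-(y))^{-M}$. This is within a factor of $2$ of the uniform distribution. So the same average is within $\zeta$ of $u(y')$, except with probability $\beta/3$. Hence $|u(y)-u(y')|>2\zeta$ has probability at most $\beta$ under $\bar Q$.

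Let $\mu$ be the uniform measure, let $u_0$ be a median of $u$, and let $U_i=\{y\mid u(y)>u_0+2\zeta i\}$. Since $\lambda(P)<1/2$, the pairs leaving $U_i$ have $\bar Q$-measure at least $\mu(U_i)/4$. So $\mu(U_{i-1}\setminus U_i)\ge\mu(U_i)/4-\beta$ for $i\ge1$. If $\mu(U_J)>8\beta$, then $\mu(U_{i-1})\ge\frac98\mu(U_i)$ for all $i\le J$, which gives $\mu(U_0)>1$. Thus $\mu(U_J)\le8\beta$, and the same bound holds for the lower tail. So $|u-u_0|\le\varepsilon$ outside a set of measure $2\varepsilon2^{-h}$. Consequently, the mean of $u$ on any set of measure at least $2^{-h}$ is within $6\varepsilon$ of its overall mean.

Let $\sigma$ be the sign of $R_j$. By balance, $(y,R_j)$ has distance at most $\varepsilon$ from a pair in which $R_j$ is drawn from $\nu$ and $y$ uniformly from $R_j^\sigma$. Hence $\Ex\phi$ changes by at most $7\varepsilon$ when $R_j$ is replaced by an independent sample from $\nu$. The claim follows by induction on $j$.
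\end{proof}

For a vertex $i$ of $F$, consider the following experiment. Choose $x_i$ uniformly. For each $j\ne i$ draw a label $R_{ij}$ of $x_i$, with sign $+$ if $(i,j)\in E(F)$ and sign $-$ otherwise.

We now run these experiments backwards. Draw $R_{ij}=R_{ji}$ from $\nu$, independently for all edges of $F$. Then draw each $x_i$ from its conditional law given the labels $R_{ij}$ in the $i$-th experiment, or arbitrarily if that law is undefined. Let $(i,j)\in E(F)$. By the claim and by balance, $(R_{ij},x_i)$ has distance at most $8k\varepsilon$ from a pair with $x_i$ uniform in $R_{ij}^+$. The same holds for $x_j$ and $R_{ij}^-$. Given $R_{ij}$, the vertices $x_i$ and $x_j$ are independent, since they depend on disjoint sets of further labels. So $(x_i,x_j)\notin E(T)$ has probability at most $16k\varepsilon+2\varepsilon$. The sum over all edges of $F$ is less than $9k^3\varepsilon<1$. Hence $T$ contains $F$, a contradiction.
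\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
We refine the colors of both inputs in rounds. In each round, choose a grid of mesh $n^{-3}$, shifted by a random multiple of $n^{-20}$. For every piece with at least $2^{Ch}$ vertices, estimate its probabilities $\pi^\sigma(y)$ by sampling, with error $n^{-20}$, and round them to the grid. If the rounded values are constant on the piece for both signs, then the piece is balanced. In that case estimate and round the probabilities $Q(y,y')$ as well. Add all rounded values to the colors, tagged with the color that defines the piece, and run $2$-WL. Stop when a round produces no refinement.

There are $O(n^2)$ rounds, and each treats $O(n^4)$ values. With probability $1-o(1)$, all estimates are accurate and no true value lies within $n^{-20}$ of a point where the rounding changes. Then the rounded estimates equal the rounded true values, so all colors are invariant. At the end, every piece with at least $2^{Ch}$ vertices satisfies the hypothesis of Lemma~\ref{lem:slow}. So Lemma~\ref{lem:lift} applies with $L=O(Mh)=O(k^{11}\log^4k)$, and the running time is $2^{O(k^{20})}\cdot n^{O(1)}$. We abort runs that take much longer, and we verify any isomorphism before accepting. So the error is one-sided.
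\end{proof}

\section*{AI Statement}

The results, proofs and text of this paper were produced by an AI system. They have not been checked by a human referee or by a proof assistant.

\end{document}
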